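\documentclass[letterpaper]{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\ii{\mathrm{i}}
\def\bA{\mathbf{A}}\def\bB{\mathbf{B}}\def\bG{\mathbf{G}}\def\bH{\mathbf{H}}
\def\bV{\mathbf{V}}\def\bW{\mathbf{W}}\def\bX{\mathbf{X}}\def\bY{\mathbf{Y}}
\def\bZ{\mathbf{Z}}\def\bu{\mathbf{u}}
\def\fn{\mathfrak{n}}\def\fm{\mathfrak{m}}\def\fB{\mathfrak{B}}
\def\cR{\mathcal{R}}\def\cN{\mathcal{N}}
\def\avO{\langle O\rangle}

\title{GOE Statistics under a First Moment Condition}
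\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove universality of the gap statistics for real symmetric $N\times N$ matrices $\bA+\bX$, where $\bA$ is an arbitrary deterministic matrix and the entries of $\bX$ are independent with an arbitrary common law, which may depend on $N$. When the spectrum has width of order one, the relevant parameter is the truncated first moment $\cR=N\E\min\{|X_{12}|,1\}$. First, if $\cR\ge(\log N)^C$, then for every $\bA$ the empirical distribution of consecutive gap ratios converges to that of the Gaussian Orthogonal Ensemble (GOE). Second, if $\cR\ll(\log N)^{-1}$ and $\bA$ is a random diagonal matrix, then the local statistics are Poisson. In particular, GOE gap statistics hold for every fixed nonconstant entry law with $\E[|z|\log^C(2+|z|)]<\infty$, and we locate the GOE--Poisson transition in the L\'evy--Rosenzweig--Porter model. The proof uses neither a local law nor the existence of a limiting spectral measure.
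\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wigner proposed that the spacings between the eigenvalues of a complicated Hamiltonian should not depend on how that Hamiltonian is built. For symmetric matrices with independent entries, this proposal became the Wigner--Dyson--Mehta conjecture, according to which the local statistics in the bulk are those of the Gaussian Orthogonal Ensemble (GOE). It was proven in \cite{ESY,TV} and subsequent works (see the book \cite{EY}), and has been extended to entries with $2+\eps$ moments \cite{Agg}, to deformed Wigner matrices \cite{LSSY}, and to Erd\H{o}s--R\'enyi graphs of degree $N^\eps$ \cite{HLY}. For recent progress on much sparser graphs, see \cite{HK,OAI}.

Finite variance is not the true boundary of this phenomenon. Cizeau and Bouchaud \cite{CB} introduced L\'evy matrices, whose entries have tail index $\alpha\in(0,2)$, and the work \cite{TBT} predicted that GOE statistics hold at all energies exactly when $\alpha\ge1$. Aggarwal, Lopatto, and Yau \cite{ALY} proved GOE statistics at all nonzero energies for $\alpha\in(1,2)$, and at small energies for almost all $\alpha$. For $\alpha<1$, a localized phase was established in \cite{BG,ABL}. The proofs in \cite{ALY} require the entries to be symmetric and to differ from a stable law by a variable of finite variance, since they analyze the fixed point equation solved by the limiting resolvent.

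The threshold $\alpha=1$ points to a principle that has nothing to do with stable laws. Anderson's count of resonances \cite{And} compares the \emph{first} absolute moment of the hopping with the level spacing. Consider $\bH=\bA+\bX$ with spectrum of width one, where $\bX$ has independent entries, and set $\cR=N\E\min\{|X_{12}|,1\}$. This count, which is widely used in the physics literature \cite{BS,KKAI,BT}, suggests the following.

\begin{description}
\item[A ($\cR\gg1$)] The eigenvectors are delocalized and the level statistics are GOE, whatever the law of the entries.
\item[B ($\cR\ll1$)] If $\bA$ is a random diagonal matrix, then the eigenvectors are localized and the level statistics are Poisson.
\end{description}

For diagonal $\bA$ and Gaussian $\bX$, this is the Rosenzweig--Porter model \cite{RP}. There the GOE side follows from the analysis of Dyson Brownian motion with regular initial data \cite{LY,ES,LSY}, and the Poisson side was proven in \cite{SW1}. Its eigenvectors were studied in \cite{SW2,Ben}, and for more general deformations of Wigner matrices in \cite{CEH}. The L\'evy \cite{BT} and log-normal \cite{KKAI} versions were proposed as models for many-body systems. In them the first and second moments predict different thresholds.

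In this paper we prove both predictions, up to powers of $\log N$, with GOE statistics understood as convergence of the empirical distribution of gap ratios. Prediction \textbf{A} holds for every entry law and every deterministic $\bA$. We assume no symmetry, smoothness, or regular variation of the law, and no regularity of the spectrum of $\bA$. For a fixed entry law, this lowers the moment needed for universality of the gap distribution to a logarithmic factor above the first.

The standard approach to universality has three steps \cite{EY}: prove a local law, deduce universality after adding a small Gaussian component, and remove that component. The first step is unavailable to us. The spectral measure of $\bH$ need not converge, and its local density can vary by powers of $N$ from one energy to another. The known results for the second step assume a regular density, and the third usually relies on the local law as well. We proceed instead as follows.

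1. We do not identify the density of states, but use the density that is actually observed. For any matrix at all, most eigenvalues lie in windows where this density satisfies crude bounds at all larger scales. In such windows we bound the resolvent by induction on the scale and on minors. This induction, and the Gaussian linearization of quadratic forms used in it, are adapted from \cite{BG,ALY}.

2. We add a Gaussian component, whose size depends on the window, and compensate by removing an equal amount of variance from the entries. The error is of order $\cR^{-1}$, up to logarithms. This is a variant of the short-time comparison arguments of \cite{TV,BY,HLY}.

3. We prove universality for $\bB+\tau^{1/2}\bW$, with $\bW$ a GOE matrix and $\bB$ \emph{arbitrary}. The spherical integral in the eigenvalue density is log-convex and symmetric, so the force that $\bB$ exerts on the $j$-th eigenvalue is monotone in $j$. This force is therefore almost constant on most blocks of consecutive eigenvalues, and such a block is conditionally a pure log-gas. We then show that these log-gases have the same gap statistics, however the other eigenvalues are placed. Conditioning on exterior particles and exploiting convexity go back to \cite{ESY,BEY}, and optimal transport was used in \cite{EHL} to characterize the sine process. Unlike \cite{BEY}, we assume no rigidity of the exterior.

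Section \ref{s:results} states our results. Section \ref{s:proofs} derives the delocalization and GOE statements from three propositions, one for each step above. These are proven in Sections \ref{s:resolvent}, \ref{s:compare}, and \ref{s:gauss}, the last using the analysis of log-gases in Section \ref{s:gas}. Section \ref{s:poisson} treats the Poisson regime.

\section{Results}\label{s:results}

For a real symmetric $N\times N$ matrix $\bH$, let $\lambda_1\le\dots\le\lambda_N$ denote its eigenvalues, $\bu_j$ corresponding unit eigenvectors, $g_j=\lambda_{j+1}-\lambda_j$ its gaps, and $\bG(z)=(\bH-z)^{-1}$ its resolvent. Throughout, $\bW$ is a GOE matrix with off-diagonal variance $1$ and diagonal variance $2$, independent of everything else.

Since the density of $\bH$ is unknown, we use ratios of gaps \cite{OH}, which need no unfolding.

\begin{definition}
A \emph{test function} is a bounded Lipschitz function $O:\R^n\to\R$, for some $n\ge1$. We set
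\[
O_j=O_j(\bH)=O\Big(\log\frac{g_{j+1}}{g_j},\dots,\log\frac{g_{j+n}}{g_{j+n-1}}\Big),
\]
with $O_j=0$ if one of these gaps is zero or undefined. Its \emph{GOE value} is $\avO=\lim_{N}N^{-1}\sum_j\E[O_j(\bW)]$. (Our proof also shows that this limit exists.)
\end{definition}

Test functions include bounded Lipschitz functions of a gap divided by the mean of any fixed number of its neighbors. So they also describe the locally unfolded spacing distribution.

In the next two theorems, $\bX$ is symmetric with zero diagonal, and its entries $X_{ab}$, $a<b$, are independent with a common law that may depend on $N$. We write
\[
\cR=N\,\E\big[\min\{|X_{12}|,1\}\big].
\]

\begin{thm}\label{t:goe}
There is an absolute constant $C_1$ such that the following holds. Suppose that $0$ is a median of $X_{12}$, and that
\begin{equation}\label{e:hyp}
N\,\E\big[\min\{X_{12}^2,1\}\big]\le\log N,\qquad\cR\ge(\log N)^{C_1}.
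\end{equation}
Then, for any test function $O$ and bounded interval $I$, the matrix $\bH=\bA+\bX$ satisfies
\[
\lim_{N\to\infty}\ \sup_{\bA}\ \E\bigg|\frac1N\sum_{j:\lambda_j\in I}\big(O_j-\avO\big)\bigg|=0,
\]
where the supremum is over all deterministic symmetric matrices $\bA$.
\end{thm}

The first condition in \eqref{e:hyp} is a normalization, which keeps the spectrum of $\bX$ from escaping to infinity too quickly. A nonzero median, or an independent random diagonal, can be absorbed in $\bA$.

\begin{thm}\label{t:poisson}
Let $\bH=\bV+\bX$, where $\bV$ is diagonal and independent of $\bX$, with independent entries having a fixed bounded continuous density $\varrho$. Suppose that $\cR\log N\to0$, and fix $E\in\R$. Then $\sum_j\delta_{N(\lambda_j-E)}$ converges to a Poisson process of intensity $\varrho(E)$. Moreover, for any $L>0$, the sum of $1-\|\bu_j\|_\infty^2$ over all $j$ with $N|\lambda_j-E|\le L$ tends to $0$ in expectation.
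\end{thm}

We record two consequences.

\begin{cor}\label{c:fixed}
Set $C_2=C_1+1$. Let $z$ be a nonconstant real random variable with $\E[|z|\log^{C_2}(2+|z|)]<\infty$, and let $\bZ$ be symmetric with independent copies of $z$ on and above the diagonal. If $\bA$ is deterministic and $\|\bA\|\le N(\log N)^{-C_2}$, then $N^{-1}\sum_jO_j(\bA+\bZ)\to\avO$ in probability, for every test function $O$.
\end{cor}

This covers L\'evy matrices with $\alpha\in(1,2)$, symmetric or not, and laws that lie in no domain of attraction. The next statement concerns the L\'evy--Rosenzweig--Porter model. Its threshold $\gamma=\alpha$ and exponent $\frac{\alpha-\gamma}{\alpha-1}$ are those predicted in \cite{BT}.

\begin{cor}\label{c:lrp}
Fix $\alpha\in(1,2)$ and $\gamma\ge1$. Let $z$ be symmetric with $cx^{-\alpha}\le\P[|z|\ge x]\le Cx^{-\alpha}$ for $x\ge1$. Let $\bH=\bV+\bX$, where $X_{12}$ has the law of $N^{-\gamma/\alpha}z$ and $\bV$ is as in Theorem \ref{t:poisson}.
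\begin{enumerate}
\item If $\gamma<\alpha$, then $N^{-1}\sum_jO_j\to\avO$ in probability. For any $\delta>0$, with probability $1-o(1)$, all but $o(N)$ eigenvectors satisfy $\|\bu_j\|_\infty^2\le N^{\delta-(\alpha-\gamma)/(\alpha-1)}$.
\item If $\gamma>\alpha$, then the conclusions of Theorem \ref{t:poisson} hold.
\end{enumerate}
\end{cor}

Theorem \ref{t:goe} follows from a quantitative statement, which does not require identically distributed entries.

\begin{definition}
Fix $M\ge1$, and let $p,w\in(0,1]$. Let $\bX$ be symmetric with zero diagonal and independent entries above it, and let $\bX'$ be an independent copy. We call $\bX$ \emph{$(p,w)$-spread} if, for all $a<b$,
\begin{equation}\label{e:spread}
\P\big[|X_{ab}-X'_{ab}|\ge w,\ |X_{ab}|\le Mw,\ |X'_{ab}|\le Mw\big]\ge p.
\end{equation}
We call it \emph{$(p,w)$-balanced} if, in addition,
\begin{equation}\label{e:tail}
\P\big[|X_{ab}|\ge x\big]\le Mpw/x\qquad\text{for all }x\in(0,1].
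\end{equation}
We write $R=Npw$ and $\sigma^2=pw^2$.
\end{definition}

Given an integer $K$, the \emph{$i$-th block} is $(\lambda_i,\dots,\lambda_{i+K+1})$, and its gap statistic is $\overline O_i=K^{-1}\sum_{j=i+1}^{i+K-n-1}O_j$. In the next two theorems $\bH=\bA+\bX$, where $\bA$ is any deterministic symmetric matrix, $I$ is any interval of length at most $1$, and $K\ge(\log N)^{10}$.

\begin{thm}\label{t:main}
There is an absolute constant $C_0$ such that the following holds for any test function $O$, any $\eps>0$, and $N\ge N_0(M,O,\eps)$. If $\bX$ is $(p,w)$-balanced, $N\sigma^2\le K$, and $R\ge K^{C_0}$, then
\[
\E\Big[\#\big\{i:\lambda_i\in I,\ |\overline O_i-\avO|>\eps\big\}\Big]\le NK^{-1/2}.
\]
\end{thm}

\begin{thm}\label{t:vectors}
Suppose that $\bX$ is $(p,w)$-spread, $R\ge K^3$, and $N\ge N_0(M)$. With probability at least $1-e^{-\sqrt K}$, all but $NK^{-1/2}$ of the indices $i$ with $\lambda_i\in I$ satisfy $\|\bu_i\|_\infty^2\le CK^3(N\sigma)^{-2}$, where $C=C(M)$.
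\end{thm}

We add three comments on the scope of these results. First, they concern most eigenvalues. We do not prove convergence of correlation functions at a fixed energy, nor delocalization of every eigenvector, so in these respects \cite{ALY} says more about the L\'evy matrices it treats. For general $\bA$ no statement at a fixed energy is possible, since that energy may lie at an edge or in a gap of the spectrum.

Second, Theorem \ref{t:main} is local. If $R\ge N^\delta$, we may take $K$ to be a power of $N$. Then GOE statistics hold in every set of more than $N^{1-c}$ consecutive eigenvalues in $I$, with $c=c(\delta)>0$.

Third, we have not optimized the powers of $\log N$, and we do not treat the range between Theorems \ref{t:goe} and \ref{t:poisson}. That range includes L\'evy matrices with $\alpha\le1$ and graphs of bounded degree.

\section{Proofs of Delocalization and Bulk Universality}\label{s:proofs}

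In Sections \ref{s:proofs}--\ref{s:gas}, $N$ is large and the constants $C,c>0$ may depend on $M$, $O$, and $\eps$. We write $a\lesssim b$ if $a\le K^{C'}b$ for an absolute constant $C'$, chosen independently of $C_0$. Note that $R\le N$ and $\sigma\ge R/N$. Until the end of this section, and in Sections \ref{s:gauss} and \ref{s:gas}, $\avO$ denotes the number provided by Proposition \ref{p:gas} below. We identify it with the GOE value in Section \ref{s:deduce}.

\subsection{Windows}

A \emph{scale} is a number $y=2^{-j}\in[N^{-2},1]$, and $y_{\min}$ is the smallest scale. We measure the number of eigenvalues within distance $y$ of $E$ by
\[
\fn(E,y)=\sum_j\log\Big(1+\frac{3y^2}{(\lambda_j-E)^2+y^2}\Big).
\]
This is increasing in $y$. Since $t\le\log(1+3t)\le3t$ on $[0,1]$, we have
\begin{equation}\label{e:n}
y\Im\Tr\bG(E+\ii y)\le\fn(E,y)\le3y\Im\Tr\bG(E+\ii y).
\end{equation}

\begin{definition}
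A \emph{window} is a pair $(E,\ell)$, where $\ell\le2K^2/N$ is a scale and $E\in\ell\mathbb Z$ is within distance $\ell$ of $I$. For a given matrix and $t\ge1$, it is \emph{$t$-dense} if
\[
\fn(E,y)\ge t^{-1}\max\{K,yN/K\}\qquad\text{for all scales }y\ge\ell.
\]
It is \emph{$t$-regular} if also $\fn(E,y)\le tK^3y/\ell$ for all scales $y\ge\ell$.
\end{definition}

Set $L_i=\lambda_{i+K+1}-\lambda_i$ and $L_i^\circ=\lambda_{i+K}-\lambda_{i+1}$. If $\lambda_i\in I$ and $L_i\le K^2/N$, the \emph{window of $i$} is obtained by letting $\ell$ be the smallest scale with $\ell\ge L_i$, and $E=\ell\lfloor\lambda_i/\ell\rfloor$. The $i$-th block then lies in $[E,E+2\ell]$.

\begin{lem}\label{l:windows}
Suppose $K^3\le N$. For any symmetric matrix, all but $CN(\log N)^2/K$ of the indices $i$ with $\lambda_i\in I$ have the following properties. The window $(E,\ell)$ of $i$ is defined and $5$-dense. If $\ell\ne y_{\min}$, then it is $5$-regular and $L_i^\circ\ge\ell/8$.
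\end{lem}

\begin{proof}
At most $K+1$ blocks begin in $I$ without being contained in it. The lengths of those contained in $I$ sum to at most $K+1$. So the window is defined for all but $CN/K$ indices, and then $\fn(E,y)\ge K/5$ for all $y\ge\ell$.

Fix a scale $y$, and partition $\R$ into intervals of length $y$. If $y\ge\ell$ and $\fn(E,y)<yN/(5K)$, then the interval containing $\lambda_i$ contains fewer than $yN/K$ eigenvalues. At most $3/y$ intervals meet $I$, so this excludes at most $3N/K$ indices for each $y$.

Now let $\ell\ne y_{\min}$, so that $L_i>\ell/2$. If $\fn(E,y)>5K^3y/\ell$ for some $y\ge\ell$, then $\Im\Tr\bG(x+\ii y)\ge cK^3/\ell$ for all $x\in[\lambda_i,\lambda_{i+K+1}]$. Since $\int\Im\Tr\bG(x+\ii y)\,dx=\pi N$, the set of such $x$ has measure at most $CN\ell/K^3$. Almost every point lies in at most $K+1$ of these intervals. Hence at most $CN/K^2$ indices are excluded for each pair $(\ell,y)$.

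Finally, if $L_i^\circ<\ell/8$, then $g_i$ or $g_{i+K}$ exceeds $3L_i/8$. Let $i_1<\dots<i_r\le i_1+K$ be indices with $N^{-2}\le L_i\le1$ and $g_{i+K}>3L_i/8$. The numbers $D_s=\lambda_{i_s+K+1}-\lambda_{i_1+K}\le L_{i_s}$ satisfy $D_s-D_{s-1}>3D_s/8$, and $D_1>3N^{-2}/8$. Thus $r\le C\log N$, and there are at most $CN(\log N)/K$ such indices in total. The case of $g_i$ is symmetric.
\end{proof}

\subsection{Three Estimates}

The first estimate bounds the resolvent in terms of the observed density. It is proven in Section \ref{s:resolvent}.

\begin{prop}\label{p:resolvent}
Suppose $R\ge K^3$. Let $\bH$ have independent entries on and above the diagonal, and let $\bH'$ be an independent copy. Assume that $\P[w\le|H_{ab}-H'_{ab}|\le2Mw]\ge p/4$ for all pairs $a<b$, with at most one exception. With probability at least $1-e^{-\sqrt K}$, every $7$-dense window $(E,\ell)$ has $\ell\ne y_{\min}$ and satisfies
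\begin{equation}\label{e:resolvent}
\max_a\Im G_{aa}(E+\ii y)\le\frac{Cy}{\sigma^2\fn(E,y)}\qquad\text{for all scales }y\ge\ell.
\end{equation}
\end{prop}

For the other two estimates, adopt the hypotheses of Theorem \ref{t:main}, fix a scale $\ell\le2K^2/N$, and set
\[
\tau=K^{10}\ell/N,\qquad\eta=K^{-12}\ell.
\]
Let $\fB$ be a set of symmetric matrices for which $(E,\ell)$ is $5$-regular. Define $\fB^+$ to be the set of $\bH_1$ for which $(E,\ell)$ is $6$-regular and there exists $\bH_0\in\fB$ such that
\[
|\lambda_j(\bH_1)-\lambda_j(\bH_0)|\le3\eta\qquad\text{whenever }\lambda_j(\bH_0)\in[E,E+2\ell].
\]
The following comparison is proven in Section \ref{s:compare}.

\begin{prop}\label{p:compare}
There is a random symmetric matrix $\bY$, independent of $\bW$, such that $\widetilde\bH=\bA+\bY+\tau^{1/2}\bW$ has the following property. Given a Borel set $\fB_E$ as above for each window $(E,\ell)$, we have
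\[
\sum_E\P[\bH\in\fB_E]\le\sum_E\P\big[\widetilde\bH\in\fB_E^+\big]+K^{C_*}N/R,
\]
where $C_*$ is an absolute constant.
\end{prop}

Call an index $i$ \emph{exceptional} if both of the following hold.
\begin{enumerate}
\item[(a)] The $i$-th block is within distance $1$ of $I$, and
\[
L_i\le2\ell,\qquad L_i^\circ\ge\frac{\ell}{16},\qquad\sum_j\frac{\ell^2}{(\lambda_j-\lambda_i)^2+\ell^2}\le100K^3.
\]
\item[(b)] Either $|\overline O_i-\avO|>\eps/2$, or more than $K(\log K)^{-1/2}$ gaps of the block are smaller than $K^{-11}\ell$.
\end{enumerate}
The last estimate is proven in Section \ref{s:gauss}.

\begin{prop}\label{p:gauss}
For any deterministic symmetric $\bB$, the expected number of exceptional indices of $\bB+\tau^{1/2}\bW$ is at most $NK^{-7}$.
\end{prop}

\subsection{Proofs of the Theorems}\label{s:deduce}

\begin{proof}[Proof of Theorem \ref{t:vectors}]
Work on the event of Proposition \ref{p:resolvent}, and let $i$ be an index retained by Lemma \ref{l:windows}. Since $|\lambda_i-E|\le\ell\le2K^2/N$, we have $u_i(a)^2\le2\ell\Im G_{aa}(E+\ii\ell)\le C\ell^2/(\sigma^2K)\le CK^3(N\sigma)^{-2}$.
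\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\ell$. Let $\fB_E$ consist of the matrices for which $(E,\ell)$ is $5$-regular and some block in $[E,E+2\ell]$ satisfies $L_i\le\ell$, $L_i^\circ\ge\ell/8$, and $|\overline O_i-\avO|>\eps$.

Let $\bH_1\in\fB_E^+$, and let $\bH_0\in\fB_E$ and $i$ be the corresponding matrix and block. We claim that $i$ is exceptional for $\bH_1$. Condition (a) follows from $6$-regularity and the definition of $\fB_E^+$. If (b) failed, then all but $K(\log K)^{-1/2}$ gaps of the block would agree for $\bH_0$ and $\bH_1$ up to a factor $1+O(K^{-1})$. The two values of $\overline O_i$ would then differ by $o(1)$, contradicting the choice of $i$.

Since $\lambda_i(\bH_1)\in[E-\ell,E+3\ell]$, each $i$ arises from at most five values of $E$. We apply Proposition \ref{p:compare}, and then Proposition \ref{p:gauss} conditionally on $\bY$, to obtain
\[
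\sum_E\P[\bH\in\fB_E]\le5NK^{-7}+K^{C_*}N/R\le6NK^{-7},
\]
provided $C_0\ge C_*+7$.

On the event of Proposition \ref{p:resolvent}, consider an index $i$ retained by Lemma \ref{l:windows} with $|\overline O_i-\avO|>\eps$. Then $\bH\in\fB_E$ for the window of $i$. A $5$-regular window has at most $CK^3$ eigenvalues in $[E,E+2\ell]$, and there are at most $C\log N$ scales. So the expectation in the theorem is at most
\[
CN(\log N)^2K^{-1}+CN(\log N)K^{-4}+Ne^{-\sqrt K}\le NK^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:goe}]
We may assume that $I$ has length at most $1$. The function $x\,\P[|X_{12}|\ge x]$ is upper semicontinuous and tends to $0$ at $0$. Let $w$ maximize it on $(0,1]$, and set $p_0=\P[|X_{12}|\ge w]$. Integrating the bound $\P[|X_{12}|\ge x]\le p_0w/x$ gives $\cR\le1+Np_0w\log N$. Also $Np_0w^2\le\log N$, so $w\le1/8$, and hence $\P[|X_{12}|\ge8w]\le p_0/8$.

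After a reflection, we may suppose that $\P[w\le X_{12}<8w]\ge7p_0/16$. Since $0$ is a median, $\P[-8w<X_{12}\le0]\ge3/8$. Thus $\bX$ is $(p_0/8,w)$-balanced with $M=8$. Taking $C_1=10C_0+2$, Theorem \ref{t:main} applies with $K=\lceil(\log N)^{10}\rceil$. The sums of $O_j$ over $\lambda_j\in I$ and of $\overline O_i$ over $\lambda_i\in I$ differ by $O(K+N/K)$. As $\eps$ is arbitrary, the theorem follows.

It remains to identify $\avO$. Apply what we have proven to $N^{-1/2}\bW$, conditioning on its diagonal and placing it in $\bA$. Its spectrum lies in $[-3,3]$ with probability $1-o(1)$. Hence $N^{-1}\sum_j\E[O_j(\bW)]$ converges to $\avO$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fixed}]
Set $s=N(\log N)^{-C_2}$. Subtract a median of $z$ from each entry of $\bZ$ to form $\bZ_0$, so that $\bZ-\bZ_0$ has rank at most one. Let $\bX$ be the off-diagonal part of $\bZ_0/s$, and condition on the diagonal. Then $\cR\ge cN/s\ge(\log N)^{C_1}$.

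For large $s$ we have $\min\{x^2/s^2,1\}\,s\log^{C_2}s\le C|x|\log^{C_2}(2+|x|)$, and the left side tends to $0$ for fixed $x$. By dominated convergence, $N\E\min\{X_{12}^2,1\}\to0$. So Theorem \ref{t:goe} applies to $(\bA+\bZ)/s$. The same limit shows that $\bZ_0/s$ is the sum of a matrix with $o(N)$ nonzero entries and one with squared Hilbert--Schmidt norm $o(N)$, in probability. By Weyl's inequalities, all but $o(N)$ eigenvalues of $(\bA+\bZ)/s$ lie in $[-2,2]$, and we take this interval as $I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lrp}]
Here $\cR$ is of order $N^{1-\gamma/\alpha}$, and $N\E\min\{X_{12}^2,1\}\le C$. Truncating the entries at a level $L\ge1$ as in the previous proof shows that the expected proportion of eigenvalues of $\bX$ outside $[-L,L]$ is at most $CL^{-\alpha}$. So the empirical spectral measures of $\bH$ are tight, and the statements on eigenvalues follow from Theorems \ref{t:goe} and \ref{t:poisson}.

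For the eigenvectors, take $w=N^{-(\gamma-1)/(\alpha-1)-\delta/2}$. If $\gamma<\alpha$ and $\delta$ is small, then $w\gg N^{-\gamma/\alpha}$. For large $M$, the matrix $\bX$ is then $(p,w)$-spread with $p=cN^{-\gamma}w^{-\alpha}$. We have $R=cN^{(\alpha-1)\delta/2}$ and $(N\sigma)^2=NwR\ge Nw$. Now apply Theorem \ref{t:vectors} with $K=\lceil(\log N)^{10}\rceil$.
\end{proof}

\section{Resolvent Estimates}\label{s:resolvent}

In this section we prove Proposition \ref{p:resolvent}. We begin with a lower bound for quadratic forms, which needs no moments and no centering.

\begin{lem}\label{l:small}
Let $h$ be a random vector with independent coordinates, and let $h'$ be an independent copy. Suppose that $\P[w\le|h_b-h'_b|\le2Mw]\ge p/4$ for all but at most one $b$. Let $\bB\ne0$ be nonnegative definite, and let $L\ge2$ satisfy $\|\bB\|\le L^{-1}\Tr\bB$ and $\max_bB_{bb}\le pL^{-1}\Tr\bB$. Then
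\[
\P\big[\langle h,\bB h\rangle\le c\sigma^2\Tr\bB\big]\le Ce^{-cL}.
\]
\end{lem}

\begin{proof}
Let $\nu_b$ be a measure of mass $p/4$ on $\{w\le|x|\le2Mw\}$ that is dominated by the law of $h_b-h_b'$. For the exceptional $b$, set $\nu_b=0$. Let $s=L/(\sigma^2\Tr\bB)$, and let $\zeta$ be a centered Gaussian vector with covariance $s\bB$. For real $\theta$,
\[
|\E e^{\ii\theta h_b}|^2=\E\cos\big(\theta(h_b-h_b')\big)\le\exp\Big(-2\int\sin^2(\theta x/2)\,\nu_b(dx)\Big).
\]
Therefore
\[
\E e^{-s\langle h,\bB h\rangle/2}=\E e^{\ii\langle h,\zeta\rangle}\le\E e^{-f(\zeta)^2},\qquad\text{where }f(\zeta)^2=\sum_b\int\sin^2(x\zeta_b/2)\,\nu_b(dx).
\]
Since $w^2sB_{bb}\le1$, we have
\[
\E f^2=\frac12\sum_b\int\big(1-e^{-x^2sB_{bb}/2}\big)\nu_b(dx)\ge c\sigma^2s\big(\Tr\bB-\max_bB_{bb}\big)\ge cL.
\]
As a function of the standard Gaussian vector underlying $\zeta$, the map $f$ is Lipschitz with constant at most $M(\sigma^2s\|\bB\|)^{1/2}\le M$. Gaussian concentration gives $\P[f^2\le cL]\le Ce^{-cL}$, after decreasing $c$. Hence $\E e^{-s\langle h,\bB h\rangle/2}\le Ce^{-cL}$, and Markov's inequality concludes the proof.
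\end{proof}

\begin{proof}[Proof of Proposition \ref{p:resolvent}]
Write $y_{\min}=2^{-J}$. For a set $T$ of indices, let $\bG^{(T)}$ be the resolvent of $\bH$ with the rows and columns in $T$ removed. Given $a\notin T$, let $h$ be the $a$-th row of $\bH$ restricted to the complement of $T\cup\{a\}$, and let $\bB=\Im\bG^{(T\cup\{a\})}(E+\ii y)$. These are independent, and the Schur complement formula gives
\begin{equation}\label{e:schur}
\big|G^{(T)}_{aa}(E+\ii y)\big|\le\langle h,\bB h\rangle^{-1}.
\end{equation}

Set $L=K^{2/3}$. There are at most $e^{C(\log N)^2}$ choices of a window, a scale $y$, a set $T$ with $|T|\le J$, and $a\notin T$. By a union bound, with probability at least $1-e^{-\sqrt K}$ we have $\langle h,\bB h\rangle\ge c\sigma^2\Tr\bB$ for every choice in which $\bB$ satisfies the hypotheses of Lemma \ref{l:small}. We work on this event and fix a $7$-dense window.

We show by induction on $j$ that, for $y=2^{-j}\ge\ell$ and $|T|\le J-j$, the bound \eqref{e:resolvent} holds for $\bG^{(T)}$. By interlacing and \eqref{e:n},
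\[
\Tr\bB\ge\frac{\fn(E,y)}{3y}-\frac{C\log N}{y}\ge\frac{\fn(E,y)}{4y}\ge c\max\Big\{\frac Ky,\frac NK\Big\}.
\]
In particular $\|\bB\|\le1/y\le L^{-1}\Tr\bB$. If $j=0$, then $B_{bb}\le1$. If $j\ge1$, the induction hypothesis gives
\[
B_{bb}\le2\Im G_{bb}^{(T\cup\{a\})}(E+2\ii y)\le CK/(\sigma^2N).
\]
In both cases $B_{bb}\le pL^{-1}\Tr\bB$, because $pN\ge R\ge K^3$ and $p\sigma^2N^2=R^2$. So $\langle h,\bB h\rangle\ge c\sigma^2\fn(E,y)/(4y)$, and \eqref{e:schur} completes the induction. The constant obtained does not depend on the previous step.

Summing \eqref{e:resolvent} over $a$ at $y=\ell$ gives $K/7\le\fn(E,\ell)\le C\ell N^{1/2}/\sigma\le C\ell N^{3/2}$. Thus $\ell\ne y_{\min}$.
\end{proof}

\section{Comparison Results}\label{s:compare}

In this section we prove Proposition \ref{p:compare}. We fix a window $(E,\ell)$, and call a matrix $t$-regular if this window is $t$-regular for it.

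\subsection{A Heuristic for the Comparison}

Ignore powers of $K$, so that the eigenvalue density in the window is $\ell^{-1}$. The second derivatives of a local observable, summed over all matrix entries, have size $\ell^{-2}$. Gaussian noise of variance $\tau$ thus has an effect of size $\tau\ell^{-2}$, which is large. We cancel it by removing variance $\tau$ from the entries of size $w$. The remainder involves one further derivative, which gains the factor $w|G_{aa}|\approx w\ell/\sigma^2$ by \eqref{e:resolvent}. Its size is therefore $\tau w/(\sigma^2\ell)\approx1/R$. Entries larger than $w$ do not spoil this, by \eqref{e:tail}.

\subsection{The Observable}

Let $\mathcal L(z)=\sum_j\log(\lambda_j-z)$ for $\Im z>0$. Then $\fn(E,y)=2\Re(\mathcal L(E+2\ii y)-\mathcal L(E+\ii y))$. Set $\eta'=K^{-5}\eta$. For each $e$ in the grid $(E+\eta\mathbb Z)\cap[E-\ell,E+3\ell]$, define the smoothed counting function
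\[
\cN_e=-\pi^{-1}\Im\mathcal L(e+\ii\eta').
\]
We also define
\[
\gamma_a=1+\sum_{y\ge\ell}\Im G_{aa}(E+\ii y),\qquad\kappa_{ab}=K^{18}(\gamma_a\gamma_b)^{1/2},
\]
where the sum is over scales. Then
\begin{equation}\label{e:gamma}
\sum_j\frac{u_j(a)^2}{|\lambda_j-E-\ii\ell|}\le C\gamma_a.
\end{equation}
For a $7$-regular matrix, \eqref{e:n} and $N\le2K^2/\ell$ give $\sum_a\gamma_a\le CK^3(\log N)/\ell$.

If $|\lambda_j-e|\ge\eta$, then $|\lambda_j-e|\ge c(\eta/\ell)|\lambda_j-E-\ii\ell|$. So for such a matrix, the sum of $\eta'/|\lambda_j-e|$ over these $j$ is at most $CK^{-2}\log N$. It follows that
\[
\#\{j:\lambda_j\le e-\eta\}-\tfrac14\le\cN_e\le\#\{j:\lambda_j<e+\eta\}+\tfrac14.
\]
Consequently, suppose two $7$-regular matrices have values of $\cN_e$ within $1/4$ for all $e$. Then the number of eigenvalues of either one in $(-\infty,e-\eta]$ is at most the number of eigenvalues of the other in $(-\infty,e+\eta)$. Hence each eigenvalue of the first in $[E,E+2\ell]$ is within $3\eta$ of the eigenvalue of the second with the same index.

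Consider the set of vectors $(\cN_e)_e$ arising from matrices in $\fB_E$. Let $\Phi$ be the indicator of its $\frac1{10}$-neighborhood in the supremum norm, convolved with a product mollifier of half-width $\frac1{10}$. For each scale $y\ge\ell$, let $\chi_y:\R\to[0,1]$ be a smooth cutoff. We take it equal to $1$ on the range of $\fn(E,y)$ allowed by $5$-regularity, and to $0$ outside the range allowed by $6$-regularity. Define
\[
F=\Phi\big((\cN_e)_e\big)\prod_{y\ge\ell}\chi_y\big(\fn(E,y)\big).
\]
By the previous paragraph,
\begin{equation}\label{e:sandwich}
\mathbf 1_{\fB_E}\le F\le\mathbf 1_{\fB_E^+}.
\end{equation}
Moreover, $F$ is a function of at most $K^{13}$ of the variables $\cN_e$ and $\fn(E,y)$, with bounded partial derivatives of order at most three.

Let $\fm(\bH)$ be the indicator that $\bH$ is $7$-regular. Let $\bH+x\Delta_{ab}$ be the result of adding $x$ to the entries $(a,b)$ and $(b,a)$, or to the single entry $(a,a)$ if $a=b$. Let $\partial_{ab}$ be the corresponding derivative.

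\begin{lem}\label{l:derivative}
Suppose $|x|\kappa_{ab}(\bH)\le1$. If either of $\bH$ and $\bH+x\Delta_{ab}$ is $6$-regular, then the other is $7$-regular. For $k\le3$, we have $|\partial_{ab}^kF(\bH+x\Delta_{ab})|\lesssim\fm(\bH)\kappa_{ab}(\bH)^k$.
\end{lem}

\begin{proof}
Every point $z$ at which $\mathcal L$ is evaluated in $F$ satisfies $|\lambda-z|\ge cK^{-17}|\lambda-E-\ii\ell|$ for all real $\lambda$. So \eqref{e:gamma} gives $|G_{ab}(z)|^2+|G_{aa}(z)G_{bb}(z)|\le CK^{-2}\kappa_{ab}^2$. For $a\ne b$, the perturbation changes $\mathcal L(z)$ by
\[
\log\big((1+xG_{ab})^2-x^2G_{aa}G_{bb}\big),
\]
and for $a=b$ by $\log(1+xG_{aa})$. These functions are analytic and $O(K^{-1})$ on the complex disk $|x|\kappa_{ab}\le2$. This proves the first claim. The second follows from Cauchy's estimates and the chain rule, since the derivatives of $F$ vanish at matrices that are not $6$-regular.
\end{proof}

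If $\bH_2=\bH_1+x\Delta_{ab}$ for any real $x$, it follows that
\begin{equation}\label{e:two}
\big|\partial_{ab}^2F(\bH_1)-\partial_{ab}^2F(\bH_2)\big|\lesssim\sum_{r=1}^2\fm(\bH_r)\kappa_{ab}(\bH_r)^2\min\big\{1,|x|\kappa_{ab}(\bH_r)\big\}.
\end{equation}
Indeed, if $|x|\kappa_{ab}(\bH_r)\le1$ for some $r$, use the lemma at $\bH_r$ with $k=3$. Otherwise, bound the two terms separately with $k=2$.

\subsection{The Interpolation}

Let $\mathcal A_{ab}$ be the event in \eqref{e:spread}, and set $v_{ab}=\E[(X_{ab}-X'_{ab})^2;\mathcal A_{ab}]\ge\sigma^2$. Note that $\tau\le2K^{12}/N^2\le\sigma^2/8$. For $\theta\in[0,\tau]$, define $\bY(\theta)$ as follows, independently for each $a<b$. On $\mathcal A_{ab}$, replace $X_{ab}$ by $(X_{ab}+X'_{ab})/2$ with probability $4\theta/v_{ab}\le1/2$. Otherwise keep $X_{ab}$. Set
\[
\bH(\theta)=\bA+\bY(\theta)+\theta^{1/2}\bW,\qquad\bY=\bY(\tau).
\]
The law of $Y_{ab}(\theta)$ dominates half that of $X_{ab}$. So Proposition \ref{p:resolvent} applies to $\bH(\theta)$ conditionally on $\bW$, even if one entry is modified. Also,
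\begin{equation}\label{e:tail2}
\P\big[|Y_{ab}(\theta)|\ge x\big]\le2Mpw/x\qquad\text{for }x\in(0,1].
\end{equation}

For smooth $f$, we have $\frac12(f(x)+f(x'))-f(\frac{x+x'}2)=\frac18(x-x')^2\,\E f''(Z)$, where $Z$ has the triangular law between $x$ and $x'$. Abbreviating $\bH=\bH(\theta)$ and $Y_{ab}=Y_{ab}(\theta)$, we deduce that
\begin{equation}\label{e:generator}
\frac{d}{d\theta}\E F(\bH)=\frac12\sum_{a<b}\E\big[\partial_{ab}^2F(\bH)-\partial_{ab}^2F(\bH^{ab})\big]+\sum_a\E\big[\partial_{aa}^2F(\bH)\big].
\end{equation}
Here $\bH^{ab}$ is obtained by replacing $Y_{ab}$ with an independent variable $Z_{ab}\in[-Mw,Mw]$. The first and last terms come from the Gaussian noise, and the middle one from the change in the law of $Y_{ab}$.

We claim that, if $\bH$ is $7$-regular and satisfies \eqref{e:resolvent}, then
\begin{equation}\label{e:norms}
\sum_a\gamma_a\lesssim\frac1\ell,\qquad\max_a\gamma_a\lesssim\frac1{\sigma^2N},\qquad\Big(\sum_a\gamma_a^{3/2}\Big)^2\lesssim\frac1{\sigma^2\ell}.
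\end{equation}
The first bound was noted above. The second uses $\fn(E,y)\ge yN/(7K)$ and $\sigma^2N\le K$. For the third, \eqref{e:n} and \eqref{e:resolvent} give
\[
\sum_a\big(\Im G_{aa}(E+\ii y)\big)^{3/2}\le C\Big(\frac{\fn(E,y)}{\sigma^2y}\Big)^{1/2}\lesssim(\sigma^2\ell)^{-1/2}
\]
for each scale $y\ge\ell$, and also $N\lesssim(\sigma^2\ell)^{-1/2}$. From \eqref{e:norms} we obtain
\begin{equation}\label{e:norms2}
w\max_{a,b}\kappa_{ab}\lesssim\frac1R,\qquad w\sum_{a,b}\kappa_{ab}^3\lesssim\frac N{R\ell},\qquad\max_a\gamma_a\sum_b\gamma_b\lesssim\frac N{R\ell}.
\end{equation}

All derivatives of $F$ appearing here are bounded by $N^C$. We may therefore discard events of probability $e^{-c(\log N)^2}$, at a total cost of $N^{-10}$.

Set $w_1=4Mw$, which is at most $1$ since $w\le K/R$. By \eqref{e:tail2}, $\P[|Y_{ab}|\le w_1]\ge1/2$. Let $\bH^\circ$ be obtained from $\bH$ by replacing $Y_{ab}$ with an independent copy conditioned on this event. The law of $\bH^\circ$ is at most twice that of $\bH$.

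First compare $\bH^\circ$ with $\bH^{ab}$, which differ by at most $2w_1$ in one pair of entries. We may assume that both satisfy the conclusion of Proposition \ref{p:resolvent}. If $\partial_{ab}^2F$ is nonzero at either one, then that matrix is $6$-regular, and so it has $2w_1\kappa_{ab}\le1$ by \eqref{e:norms2}, for $C_0$ large. By Lemma \ref{l:derivative}, $\bH^\circ$ is then $7$-regular, and hence $2w_1\kappa_{ab}(\bH^\circ)\le1$. A second application of the lemma gives
\[
\big|\partial_{ab}^2F(\bH^\circ)-\partial_{ab}^2F(\bH^{ab})\big|\lesssim\fm(\bH^\circ)\,w\,\kappa_{ab}(\bH^\circ)^3.
\]

Next compare $\bH$ with $\bH^\circ$ using \eqref{e:two}, where $|x|\le|Y_{ab}|+w_1$. The variable $Y_{ab}$ is independent of $\bH^\circ$. For any $\kappa\ge1$, \eqref{e:tail2} gives $\E\min\{1,|Y_{ab}|\kappa\}\le\kappa\,\E\min\{1,|Y_{ab}|\}\lesssim w\kappa$. So the term of \eqref{e:two} involving $\bH^\circ$ again has expectation $\lesssim\E[\fm(\bH)w\kappa_{ab}(\bH)^3]$.

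The last sum in \eqref{e:generator} is controlled by $\sum_a\gamma_a^2$. Altogether, \eqref{e:norms2} yields
\begin{equation}\label{e:almost}
\Big|\frac{d}{d\theta}\E F(\bH)\Big|\lesssim\E\bigg[\fm(\bH)\Big(\frac N{R\ell}+\sum_{a<b}\kappa_{ab}^2\min\{1,|Y_{ab}|\kappa_{ab}\}\Big)\bigg]+N^{-10}.
\end{equation}

In the remaining sum, $\kappa_{ab}$ depends on $Y_{ab}$. We handle this with a bound that is uniform over sets of indices. Outside an event of probability $e^{-c(\log N)^2}$, for all dyadic $x\in[w,1]$ and all sets $U,U'$,
\begin{equation}\label{e:discrepancy}
\#\{(a,b)\in U\times U':|Y_{ab}|\ge x\}\le C\frac{pw}x|U||U'|+C(|U|+|U'|)(\log N)^2.
\end{equation}
Indeed, a sum of independent Bernoulli variables with mean $\mu$ exceeds $2\mu+t$ with probability at most $e^{-t}$. We use this with \eqref{e:tail2}, and take a union bound over the at most $N^{|U|+|U'|}$ pairs of sets of given sizes.

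The entries with $|Y_{ab}|<2w$ contribute at most $2w\sum\kappa_{ab}^3$ to the sum in \eqref{e:almost}. Group the others by the largest dyadic $x\le\min\{|Y_{ab}|,1\}$, and by the dyadic level sets $U=\{a:\beta\le\gamma_a<2\beta\}$ and $U'=\{b:\beta'\le\gamma_b<2\beta'\}$. There are $O((\log N)^3)$ groups. By \eqref{e:discrepancy} and \eqref{e:norms2}, each contributes
\[
\lesssim pw\,(\beta\beta')^{3/2}|U||U'|+\beta\beta'(|U|+|U'|)\lesssim w\Big(\sum_a\gamma_a^{3/2}\Big)^2+\max_a\gamma_a\sum_b\gamma_b\lesssim\frac N{R\ell}.
\]
Thus the right side of \eqref{e:almost} is $\lesssim\frac N{R\ell}\E[\fm(\bH)]+N^{-10}$.

For any matrix, $\sum_{E\in\ell\mathbb Z}\fn(E,\ell)\le CN$. So at most $CN/K$ windows of scale $\ell$ are $7$-regular. Summing over the $O(N^2)$ values of $E$ and integrating over $\theta\in[0,\tau]$, we get
\[
\sum_E\big|\E F(\bH(0))-\E F(\bH(\tau))\big|\lesssim\tau\frac{N^2}{R\ell}\lesssim\frac NR.
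\]
Together with \eqref{e:sandwich}, this proves Proposition \ref{p:compare}. \qed

\section{Gaussian Perturbations of Arbitrary Matrices}\label{s:gauss}

In this section we prove Proposition \ref{p:gauss} by reducing it to a statement about log-gases.

\subsection{Log-Gases}

\begin{definition}
Fix finitely many distinct \emph{frozen} points $\dots<x_{-1}<x_0<x_{K+1}<x_{K+2}<\cdots$, which include $x_0$ and $x_{K+1}$, and fix $\bar x\in(x_0,x_{K+1})$. The associated \emph{gas} is the probability measure on
\[
\Sigma=\big\{(x_1,\dots,x_K):x_0<x_1<\dots<x_K<x_{K+1},\ x_1+\dots+x_K=K\bar x\big\}
\]
with density proportional to $e^{-U}$, where $U=-\sum\log(x_j-x_m)$. This sum, and all sums over pairs below, run over $m<j$ with at least one index in $[1,K]$.

The function $U$ is strictly convex and has a unique minimizer $x^*\in\Sigma$, with gaps $g_m^*=x_{m+1}^*-x_m^*$. The gas is \emph{tame} if $g_m^*\ge K^{-10}(x_{K+1}-x_0)$ for $0\le m\le K$. We write $\overline O=K^{-1}\sum_{j=1}^{K-n-1}O_j$, computed from the gaps of $x$.
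\end{definition}

The following is proven in Section \ref{s:gas}.

\begin{prop}\label{p:gas}
For each test function $O$, there is a number $\avO$ with the following property. For any $\eps>0$ there are $C,c>0$ such that every tame gas satisfies $\P[|\overline O-\avO|>\eps]\le Ce^{-cK}$.
\end{prop}

The minimizer satisfies, for some Lagrange multiplier $f\in\R$,
\begin{equation}\label{e:equilibrium}
\sum_{j\ne m}\frac1{x_m^*-x_j^*}=f\qquad\text{for }1\le m\le K.
\end{equation}
For each pair, set $r_{mj}=(x_j-x_m)/(x_j^*-x_m^*)$ and $t_{mj}=(r_{mj}-1)^2/r_{mj}$.

\begin{lem}\label{l:energy}
For any gas, $\sum\E t_{mj}=K-1$ and $\P\big[\sum(r_{mj}-1-\log r_{mj})>2K\big]\le(2/e)^K$.
\end{lem}

\begin{proof}
By \eqref{e:equilibrium}, $\langle\nabla U(x^*),x-x^*\rangle=0$ on $\Sigma$, which says that $\sum(r_{mj}-1)=0$. Hence
\[
\langle\nabla U(x),x-x^*\rangle=\sum t_{mj},\qquad U(x)-U(x^*)=\sum(r_{mj}-1-\log r_{mj}).
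\]
The density vanishes on the boundary of $\Sigma$, which has dimension $K-1$. So the first claim follows by integration by parts. By convexity, $U(\frac{x+x^*}2)-U(x^*)\le\frac12(U(x)-U(x^*))$. A change of variables then gives $\E e^{(U-U(x^*))/2}\le2^{K-1}$, which implies the second claim.
\end{proof}

\begin{lem}\label{l:tame}
Suppose that $x_{K+1}-x_0\le2\ell$, that $x_K^*-x_1^*\ge\ell/(128K)$, and that the frozen points satisfy $\sum_j\ell^2/((x_j-x_0)^2+\ell^2)\le100K^3$. For large $K$, we have $g_m^*\ge2K^{-10}\ell$ for $0\le m\le K$. In particular, the gas is tame.
\end{lem}

\begin{proof}
Call a point of $x^*$, frozen or not, \emph{near} if it is within distance $\ell$ of $[x_0,x_{K+1}]$. There are at most $CK^3$ near points. For $0\le m\le K$, let $P_m$ be the sum of $(x_{j'}^*-x_j^*)^{-1}$ over all near points with $j\le m<j'$. Then $1/g_m^*\le P_m\le CK^6/g_m^*$.

The difference $P_{m-1}-P_m$ is the part of the sum \eqref{e:equilibrium} that comes from near points. The remaining part varies by at most $CK^3/\ell$ as $m$ varies. So $P_m$ is within $CK^4/\ell$ of an affine function of $m$, which we may take to be nonnegative on $[0,K]$.

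Some $m\in[1,K-1]$ has $g_m^*\ge c\ell/K^2$, and so $P_m\le CK^8/\ell$. A nonnegative affine function on $[0,K]$ is bounded by $K$ times its value at any point of $[1,K-1]$. Hence $1/g_m^*\le CK^9/\ell$ for all $m$.
\end{proof}

\subsection{Proof of Proposition \ref{p:gauss}}

The ordered eigenvalues of $\bB+\tau^{1/2}\bW$ have density proportional to
\[
\prod_{m<j}(\lambda_j-\lambda_m)\,e^{-|\lambda|^2/4\tau}\,\mathcal I(\lambda),\qquad\text{where }\mathcal I(\lambda)=\int\exp\Big(\frac1{2\tau}\sum_j\lambda_j\langle\bu_j,\bB\bu_j\rangle\Big)d\bu,
\]
and the integral is over Haar distributed orthonormal bases. Define
\[
a_j=2\tau\,\partial_j\log\mathcal I(\lambda)=\E\big[\langle\bu_j,\bB\bu_j\rangle\,\big|\,\lambda\big].
\]
The function $\log\mathcal I$ is convex and invariant under permutations. Comparing its gradient at $\lambda$ with its gradient at a transposition of $\lambda$ shows that
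\begin{equation}\label{e:monotone}
a_1\le a_2\le\dots\le a_N.
\end{equation}
Moreover, $|a_j-\lambda_j|\le\zeta$, where $\zeta=\tau^{1/2}\E[\|\bW\|\,|\,\lambda]$ satisfies $\E\zeta\le C(\tau N)^{1/2}\le C$.

Let $\mathcal F_i$ be generated by the sum $\lambda_{i+1}+\dots+\lambda_{i+K}$ and the eigenvalues not appearing in it. These data define a gas $Q_i$. The conditional law $P_i$ of $(\lambda_{i+1},\dots,\lambda_{i+K})$ given $\mathcal F_i$ has a smooth positive density $h$ with respect to $Q_i$. The gradient of $\log h$ along $\Sigma$ is the projection of the vector $((a_j-\lambda_j)/2\tau)_j$ onto the vectors of sum zero. By \eqref{e:monotone},
\[
|\nabla\log h|\le K^{1/2}(a_{i+K}-a_{i+1}+L_i)/\tau.
\]

We now use the $L^1$ Poincar\'e inequality, which follows from the isoperimetric inequality of \cite{LS} and the coarea formula. If $Q$ is a log-concave probability measure on a convex set of diameter $D$, then $\E_Q|h-\E_Qh|\le CD\,\E_Q|\nabla h|$ for smooth $h$, with $C$ absolute. Here $D\le K^{1/2}L_i$, and $\E_{Q_i}|\nabla h|=\E_{P_i}|\nabla\log h|$. Hence
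\[
\|P_i-Q_i\|_{\mathrm{TV}}\le\frac{CKL_i}\tau\,\E\big[a_{i+K}-a_{i+1}+L_i\,\big|\,\mathcal F_i\big].
\]

Let $\mathcal E_i\in\mathcal F_i$ be the event that the $i$-th block is within distance $1$ of $I$, that $L_i\le2\ell$, and that the frozen points satisfy the bound in Lemma \ref{l:tame}. Condition (a) implies $\mathcal E_i$. Each increment of $a$ or of $\lambda$ belongs to at most $K+1$ blocks. By \eqref{e:monotone}, the increments of $a$ over the indices in question add up to at most $3+2\zeta$. Therefore
\begin{equation}\label{e:tv}
\sum_i\E\big[\mathbf 1_{\mathcal E_i}\|P_i-Q_i\|_{\mathrm{TV}}\big]\le CK^2\ell/\tau=CNK^{-8}.
\end{equation}

It remains to bound the $Q_i$-probability that $i$ is exceptional, on $\mathcal E_i$. By Lemma \ref{l:energy}, we may assume that $\sum(r_{mj}-1-\log r_{mj})\le2K$. Each term of this sum is nonnegative. So $r_{1K}\le8K$, and at most $2K/(\log K-1)$ gaps have $r_{m,m+1}<1/K$.

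If $x_K^*-x_1^*<\ell/(128K)$, then $L_i^\circ<\ell/16$ and (a) fails. Otherwise Lemma \ref{l:tame} applies. Then the second alternative in (b) fails, and the first has probability at most $Ce^{-cK}$ by Proposition \ref{p:gas}. With \eqref{e:tv}, the expected number of exceptional indices is at most $CNK^{-8}+CNe^{-cK}\le NK^{-7}$. \qed

\section{Gap Statistics of Log-Gases}\label{s:gas}

In this section we prove Proposition \ref{p:gas}. We show that the minimizer is locally a lattice, and then couple two gases on short stretches.

\subsection{The Minimizer}

\begin{lem}\label{l:flat}
For a tame gas,
\begin{equation}\label{e:flat}
\sum_{m=1}^{K-2}\frac{(g_m^*-g_{m+1}^*)^2}{g_m^*g_{m+1}^*}\le2+40\log K.
\end{equation}
Moreover, for $1\le m\le K-1$,
\begin{equation}\label{e:sumrule}
\sum_{j\ne m,m+1}\frac{(g_m^*)^2}{(x_{m+1}^*-x_j^*)(x_m^*-x_j^*)}=2.
\end{equation}
\end{lem}

\begin{proof}
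We drop the stars. Subtracting the equations \eqref{e:equilibrium} for $m$ and $m+1$ gives \eqref{e:sumrule}.

Let $j_-$ and $j_+$ be the smallest and largest indices of all the points. Perform the same subtraction after shifting the summation index by one in the equation for $m+1$. With $B_{mj}=(x_m-x_j)^{-1}(x_{m+1}-x_{j+1})^{-1}>0$, this gives
\[
\sum_{j\ne m}(g_m-g_j)B_{mj}=\frac1{x_{m+1}-x_{j_-}}+\frac1{x_{j_+}-x_m},
\]
where $j_-\le j<j_+$. Multiply by $g_m$, and sum over $m\in[1,K-1]$. Since $B$ is symmetric and $B_{m,m+1}=(g_mg_{m+1})^{-1}$, the left side of \eqref{e:flat} is at most
\begin{equation}\label{e:cross}
\sum_{m=1}^{K-1}\bigg(\sum_{j\ge K}g_mg_jB_{mj}+\frac{g_m}{x_{j_+}-x_m}\bigg)
\end{equation}
plus its mirror image.

Let $\Gamma_j=[x_j,x_{j+1}]$ and $\Gamma_{j_+}=[x_{j_+},\infty)$. For $j\ge m+2$, we have
\[
g_mg_jB_{mj}\le-\log(1-g_mg_jB_{mj})=\int_{\Gamma_m}\int_{\Gamma_j}\frac{dy\,dx}{(x-y)^2}.
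\]
Similarly, $g_m/(x_{j_+}-x_m)$ is at most this integral with $j=j_+$. The one adjacent pair, $(m,j)=(K-1,K)$, contributes $1$. So \eqref{e:cross} is at most
\[
1+\int_{x_1}^{x_{K-1}}\frac{dx}{x_K-x}+\int_{x_{K-1}}^{x_K}\frac{dx}{x_{K+1}-x}\le1+20\log K,
\]
by tameness. The mirror image obeys the same bound.
\end{proof}

\subsection{A Transport Inequality}

\begin{lem}\label{l:transport}
Let $\rho,\widetilde\rho\in W^{1,1}$ be compactly supported probability densities on a Euclidean space, and let $\Psi\ge0$ be $C^1$ and Lipschitz. There is a coupling $(\xi,\widetilde\xi)$ of $\rho$ and $\widetilde\rho$ such that
\[
\E\big\langle\nabla\Psi(\xi-\widetilde\xi),\ \nabla\log\rho(\xi)-\nabla\log\widetilde\rho(\widetilde\xi)\big\rangle\ge0.
\]
\end{lem}

\begin{proof}
Take a coupling that minimizes $\E\Psi(\xi-\widetilde\xi)$. By Kantorovich duality \cite[Theorem 5.10]{Vil}, there are Lipschitz functions with $\phi(x)+\widetilde\phi(y)\le\Psi(x-y)$ for all $x,y$, and with equality almost surely at $(\xi,\widetilde\xi)$. Both functions are differentiable almost everywhere. So, almost surely, $\nabla\phi(\xi)=\nabla\Psi(\xi-\widetilde\xi)=-\nabla\widetilde\phi(\widetilde\xi)$.

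The function $v\mapsto\E\phi(\xi+v)+\E\widetilde\phi(\widetilde\xi+v)$ is maximal at $v=0$. It is $C^2$, since the potentials are Lipschitz and the densities are in $W^{1,1}$. Its Laplacian at $0$ equals $-\int\nabla\phi\cdot\nabla\rho-\int\nabla\widetilde\phi\cdot\nabla\widetilde\rho$. This is nonpositive, which is the claim.
\end{proof}

\subsection{Proof of Proposition \ref{p:gas}}

\emph{Step 1: Concentration.} Suppose $x,x'\in\Sigma$ have gaps $g,g'$ and satisfy $|\overline O(x)-\overline O(x')|\ge\eps$. Since $O$ is bounded and Lipschitz, $\sum_m\min\{1,|\log(g_m/g_m')|\}\ge c\eps K$. Every term of $U$ is convex, so
\[
\frac{U(x)+U(x')}2-U\Big(\frac{x+x'}2\Big)\ge\sum_m\log\frac{g_m+g_m'}{2(g_mg_m')^{1/2}}\ge c\eps^2K.
\]
As in \cite{Mau}, the Pr\'ekopa--Leindler inequality now gives $\P[\overline O\le s]\,\P[\overline O\ge s+\eps]\le e^{-c\eps^2K}$ for all $s$. So $\overline O$ is exponentially concentrated around its median, and hence around its mean.

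It therefore suffices to show that the means of $\overline O$ under two tame gases differ by $o(1)$, uniformly as both particle numbers tend to infinity. We may then let $\avO$ be the limit of these means. We mark quantities belonging to the second gas with a tilde.

\emph{Step 2: Choice of a length.} For $d\ge1$, set $e(d)=K^{-1}\sum_{m=1}^{K-d}\E t_{m,m+d}$. By Lemma \ref{l:energy}, $\sum_de(d)\le1$. Fix a large integer $q$. Summing the left side below over $k\in\{2^q,2^{q+1},\dots,2^{2q}\}$ shows that one of these values satisfies
\begin{equation}\label{e:pigeon}
\sum_{d\le k}(d/k)^2\big(e(d)+\widetilde e(d)\big)\le3/q.
\end{equation}
From now on, $o(1)$ refers to $K,\widetilde K\to\infty$ with $q$ fixed, and constants do not depend on $q$.

Let $J\subset[1,K]$ be a set of $k$ consecutive indices, and let $g^*$ be the first gap of $x^*$ in $J$. Call $J$ \emph{flat} if all indices within distance $2k$ of $J$ lie in $[1,K]$, and the ratio of any two consecutive gaps of $x^*$ there is within $K^{-1/4}$ of $1$. All these gaps then equal $(1+o(1))g^*$. By \eqref{e:flat}, all but $o(K)$ of the sets $J$ are flat.

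For flat $J$ and $m\in J$, set $\omega_{mj}=g^*/|x_m^*-x_j^*|$. The terms of \eqref{e:sumrule} with $|j-m|\le k$ add up to $2-\frac1k-\frac1{k+1}+o(1)$. The others are positive, and at least $c\,\omega_{mj}^2$. Thus
\begin{equation}\label{e:omega}
\omega_{mj}\le\frac2{|m-j|}\quad\text{for }|m-j|\le k,\qquad\sum_{j:|m-j|>k}\omega_{mj}^2\le\frac Ck.
\end{equation}

Choose a flat $J$ uniformly at random, independently of $x$, and define
\[
\xi_m=\frac1{g^*}\Big(x_m-\frac1k\sum_{j\in J}x_j\Big),\qquad m\in J.
\]
We view $\xi$ as an element of the space $\mathcal V\subset\R^k$ of vectors with sum zero. Let $\xi^*$ be defined in the same way from $x^*$. It is within $o(1)$ of the centered lattice with unit spacing.

\emph{Step 3: Two estimates.} We use the elementary bounds $|r-1|\le t+t^{1/2}$ and $|r^{-1}-1|\le t+t^{1/2}$, where $t=(r-1)^2/r$. First, $|\xi_m-\xi_m^*|\le2k^{-1}\sum_{j\in J}|m-j||r_{mj}-1|$. Each pair lies in at most $k$ of the sets $J$. So \eqref{e:pigeon} and the Cauchy--Schwarz inequality give
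\begin{equation}\label{e:rigid}
\frac1k\,\E\sum_{m\in J}|\xi_m-\xi_m^*|\le\frac Ck\sum_{d<k}d\big(e(d)+e(d)^{1/2}\big)\le C(k/q)^{1/2}.
\end{equation}

Second, consider the change in the force exerted by the points outside $J$, namely
\[
\mathfrak f_m=g^*\sum_{j\notin J}\Big(\frac1{x_m-x_j}-\frac1{x_m^*-x_j^*}\Big),\qquad|\mathfrak f_m|\le\sum_{j\notin J}\omega_{mj}\big(t_{mj}+t_{mj}^{1/2}\big).
\]
We claim that
\begin{equation}\label{e:force}
\E\sum_{m\in J}|\mathfrak f_m|\le Ck^{1/2}.
\end{equation}
A pair at distance $d\le k$ is separated by at most $2d$ of the sets $J$. By \eqref{e:omega}, such pairs contribute at most $C\sum_{d\le k}(e(d)+e(d)^{1/2})\le Ck^{1/2}$. For the other pairs, let $T_m=\sum_j\E t_{mj}$, so that $\sum_{m=1}^KT_m\le2K$. By \eqref{e:omega} and the Cauchy--Schwarz inequality, they contribute at most $CkK^{-1}\sum_mk^{-1/2}(T_m+T_m^{1/2})\le Ck^{1/2}$. This proves \eqref{e:force}.

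\emph{Step 4: The coupling.} Moving the points of $J$ by a vector in $\mathcal V$ preserves the sum constraint in $\Sigma$. The function $e^{-U}$, extended by zero, is Lipschitz on that hyperplane. Integrating by parts, we find that $\xi$ has a density $\rho\in W^{1,1}(\mathcal V)$, and that $\nabla\log\rho(\xi)$ is the conditional expectation given $\xi$ of
\[
\Pi\Big(g^*\sum_{j\ne m}\frac1{x_m-x_j}\Big)_{m\in J},
\]
where $\Pi$ is the orthogonal projection onto $\mathcal V$. Write $S_m(\xi)=\sum_{j\in J\setminus\{m\}}(\xi_m-\xi_j)^{-1}$, so that $S(\xi)\in\mathcal V$. By \eqref{e:equilibrium}, the $m$-th entry of the vector being projected is $S_m(\xi)-S_m(\xi^*)+g^*f+\mathfrak f_m$. The projection removes the constant $g^*f$. Also, $S(\xi^*)$ is within $o(1)$ of a vector that is the same for both gases.

Set $T=k^{1/2}q^{-1/4}$. Let $\psi$ be the convex function with $\psi(0)=0$ and $\psi'(s)=\max\{-T,\min\{s,T\}\}$. Apply Lemma \ref{l:transport} on $\mathcal V$ with $\Psi(v)=\sum_m\psi(v_m)$, and write $v=\xi-\widetilde\xi$. The entries of $\nabla\Psi=\Pi(\psi'(v_m))_m$ are bounded by $2T$. So \eqref{e:force} gives
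\[
\E\sum_{m<j}\frac{(\psi'(v_j)-\psi'(v_m))(v_j-v_m)}{(\xi_j-\xi_m)(\widetilde\xi_j-\widetilde\xi_m)}=-\E\big\langle\nabla\Psi(v),S(\xi)-S(\widetilde\xi)\big\rangle\le CTk^{1/2}=Ckq^{-1/4}.
\]

All terms on the left are nonnegative. Let $\delta_m$ and $\widetilde\delta_m$ be the gaps of $\xi$ and $\widetilde\xi$. If $|v_m|,|v_{m+1}|\le T$, then the term with $j=m+1$ equals
\[
\frac{(\delta_m-\widetilde\delta_m)^2}{\delta_m\widetilde\delta_m}\ge\Big(\log\frac{\delta_m}{\widetilde\delta_m}\Big)^2.
\]
By \eqref{e:rigid}, the expected number of $m$ with $|v_m|>T$ is at most $Ckq^{-1/4}$. Therefore
\[
\frac1k\,\E\sum_m\min\big\{1,|\log(\delta_m/\widetilde\delta_m)|\big\}\le Cq^{-1/8}.
\]

The mean of $\overline O$ equals the expected average of the $O_j$ computed from $\xi$, up to $O(n/k)+o(1)$. So the two means differ by at most $Cq^{-1/8}+o(1)$. Since $q$ is arbitrary, this completes the proof. \qed

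\section{Poisson Statistics}\label{s:poisson}

In this section we prove Theorem \ref{t:poisson}, in the spirit of \cite{AM,Min}. We use Wegner's estimate \cite{Weg}: if $\bB$ is a fixed symmetric $k\times k$ matrix and $\bV$ is diagonal with independent entries of density $\varrho$, then the expected number of eigenvalues of $\bB+\bV$ in an interval $J$ is at most $\|\varrho\|_\infty k|J|$. Set $s=1-1/\log N$. Then $\E\|(\bB+\bV-E')^{-1}\|^s\le Ck\log N$ for all real $E'$.

Let $h$ be the first row of $\bH$ with its diagonal entry removed, and let $\bH^{(1)}$ be the complementary minor. Set $\psi=(\bH^{(1)}-E')^{-1}h$.

\begin{lem}\label{l:psi}
Uniformly in $E'\in\R$, we have $\|\psi\|\to0$ and $\langle h,\psi\rangle\to0$ in probability.
\end{lem}

\begin{proof}
Let $\chi<\infty$ be the supremum of $\E\|\bG(E')e_1\|^s$ over $E'$ and over all matrix sizes up to $N$, with the entry law held fixed. Set $\cR'=N\E[|X_{12}|^s\,|\,|X_{12}|\le1]$. Since $x^s\le e^2x$ for $x\ge N^{-2}$, we have $\cR'\le C\cR+CN^{1-2s}=o(1/\log N)$.

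Let $T$ be the component of $1$ in the graph of pairs with $|X_{ab}|>1$. This graph has mean degree at most $\cR=o(1)$, so $\E|T|^2\le C$. Block inversion gives
\[
\|\bG e_1\|\le\|\bG_{TT}\|\Big(1+\sum_{a\in T,\,b\notin T}|X_{ab}|\,\|\bG^{(T)}e_b\|\Big),
\]
where $\bG_{TT}$ is the $T\times T$ block of $\bG$. Only the first factor depends on the entries of $\bV$ in $T$, and Wegner's estimate applies to it by the Schur complement formula. Given $T$, the minor on its complement has its unconditioned law. It is independent of the connecting entries, which are conditioned to be at most $1$ in absolute value. Hence $\chi\le C(\log N)(1+\cR'\chi)$, and so $\chi\le C\log N$.

It follows that $\E[\|\psi\|^s;\|h\|_\infty\le1]\le\cR'\chi\to0$. Also $\|h\|\to0$ in probability, since $N\E\min\{X_{12}^2,1\}\le\cR$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poisson}]
Let $\Xi=\sum_j\delta_{N(\lambda_j-E)}$. Define $\Xi^{(1)}$ in the same way from $\bH^{(1)}$; it is tight by Wegner's estimate. Let $E'=E+x/N$ with $x$ bounded. We have
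\[
\bH-E'=\mathbf S^{\top}\begin{pmatrix}d&0\\0&\bH^{(1)}-E'\end{pmatrix}\mathbf S,\qquad\mathbf S=\begin{pmatrix}1&0\\\psi&\mathrm{Id}\end{pmatrix},\qquad d=V_1-E'-\langle h,\psi\rangle.
\]
By Ostrowski's theorem \cite[Theorem 4.5.9]{HJ}, the ordered eigenvalues of $\bH-E'$ equal those of the block diagonal matrix up to factors $1+O(\|\psi\|)$, when $\|\psi\|\le1$.

Fix a continuous, compactly supported $\phi\ge0$. Since $V_1$ has a bounded density, $N|d|\to\infty$ in probability. So Lemma \ref{l:psi} gives $\Xi(\phi)-\Xi^{(1)}(\phi)\to0$ in probability. Now let $\bH_{E'}$ be the matrix with $V_1$ replaced by $E'+\langle h,\psi\rangle$, so that $d=0$. Then $E'$ is an eigenvalue, with eigenvector proportional to $(1,-\psi)$. The sum of $\phi$ over the other rescaled eigenvalues is again $\Xi^{(1)}(\phi)+o(1)$ in probability.

We have $\partial\lambda_j/\partial V_1=u_j(1)^2$. Changing variables from $V_1$ to $\lambda_j$ gives, for nonnegative $\Theta$,
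\begin{equation}\label{e:palm}
N\,\E\sum_ju_j(1)^2\,\Theta(\lambda_j,\bH)=\int\E\big[\varrho(E'+\langle h,\psi\rangle)\,\Theta(E',\bH_{E'})\big]\,dx.
\end{equation}
If $\Theta$ is invariant under permutations of the coordinates, the left side equals $\E\sum_j\Theta(\lambda_j,\bH)$.

Apply this to the derivative of $\Lambda(t)=\E e^{-t\Xi(\phi)}$. By the previous paragraph, the continuity of $\varrho$, and dominated convergence,
\[
\Lambda'(t)=-\varrho(E)\Lambda(t)\int\phi e^{-t\phi}\,dx+o(1),
\]
boundedly for $t\in[0,1]$. Hence $\Lambda(1)\to\exp(-\varrho(E)\int(1-e^{-\phi})\,dx)$, which is the Poisson Laplace functional.

Finally, apply \eqref{e:palm} with $\Theta$ equal to $1-\|\bu_j\|_\infty^2$ times the indicator of $N|\lambda_j-E|\le L$. On the right side, this quantity is at most $\min\{1,\|\psi\|^2\}$. So the integral tends to $0$ by Lemma \ref{l:psi}.
\end{proof}

\begin{thebibliography}{99}
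\bibitem{Agg} A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{ABL} A. Aggarwal, C. Bordenave, and P. Lopatto, Mobility edge for L\'evy matrices, arXiv:2210.09458.
\bibitem{ALY} A. Aggarwal, P. Lopatto, and H.-T. Yau, GOE statistics for L\'evy matrices, \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{And} P. W. Anderson, Absence of diffusion in certain random lattices, \emph{Phys. Rev.} 109 (1958).
\bibitem{Ben} L. Benigni, Eigenvectors distribution and quantum unique ergodicity for deformed Wigner matrices, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{BT} G. Biroli and M. Tarzia, L\'evy--Rosenzweig--Porter random matrix ensemble, \emph{Phys. Rev. B} 103 (2021).
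\bibitem{BS} E. Bogomolny and M. Sieber, Power-law random banded matrices and ultrametric matrices: eigenvector distribution in the intermediate regime, \emph{Phys. Rev. E} 98 (2018).
\bibitem{BG} C. Bordenave and A. Guionnet, Localization and delocalization of eigenvectors for heavy-tailed random matrices, \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{BEY} P. Bourgade, L. Erd\H{o}s, and H.-T. Yau, Universality of general $\beta$-ensembles, \emph{Duke Math. J.} 163 (2014).
\bibitem{BY} P. Bourgade and H.-T. Yau, The eigenvector moment flow and local quantum unique ergodicity, \emph{Comm. Math. Phys.} 350 (2017).
\bibitem{CEH} G. Cipolloni, L. Erd\H{o}s, and J. Henheik, On a Rosenzweig--Porter-type model, arXiv:2607.02446.
\bibitem{CB} P. Cizeau and J.-P. Bouchaud, Theory of L\'evy matrices, \emph{Phys. Rev. E} 50 (1994).
\bibitem{EHL} M. Erbar, M. Huesmann, and T. Lebl\'e, The one-dimensional log-gas free energy has a unique minimizer, \emph{Comm. Pure Appl. Math.} 74 (2021).
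\bibitem{ESY} L. Erd\H{o}s, B. Schlein, and H.-T. Yau, Universality of random matrices and local relaxation flow, \emph{Invent. Math.} 185 (2011).
\bibitem{ES} L. Erd\H{o}s and K. Schnelli, Universality for random matrix flows with time-dependent density, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).
\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, \emph{A Dynamical Approach to Random Matrix Theory}, American Mathematical Society, 2017.
\bibitem{HK} J. Henheik and A. Knowles, Bernoulli flow for Erd\H{o}s--R\'enyi graphs, arXiv:2609.15566.
\bibitem{HJ} R. Horn and C. Johnson, \emph{Matrix Analysis}, 2nd ed., Cambridge University Press, 2013.
\bibitem{HLY} J. Huang, B. Landon, and H.-T. Yau, Bulk universality of sparse random matrices, \emph{J. Math. Phys.} 56 (2015).
\bibitem{KKAI} I. Khaymovich, V. Kravtsov, B. Altshuler, and L. Ioffe, Fragile extended phases in the log-normal Rosenzweig--Porter model, \emph{Phys. Rev. Research} 2 (2020).
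\bibitem{LSY} B. Landon, P. Sosoe, and H.-T. Yau, Fixed energy universality of Dyson Brownian motion, \emph{Adv. Math.} 346 (2019).
\bibitem{LY} B. Landon and H.-T. Yau, Convergence of local statistics of Dyson Brownian motion, \emph{Comm. Math. Phys.} 355 (2017).
\bibitem{LSSY} J. O. Lee, K. Schnelli, B. Stetler, and H.-T. Yau, Bulk universality for deformed Wigner matrices, \emph{Ann. Probab.} 44 (2016).
\bibitem{LS} L. Lov\'asz and M. Simonovits, Random walks in a convex body and an improved volume algorithm, \emph{Random Structures Algorithms} 4 (1993).
\bibitem{Mau} B. Maurey, Some deviation inequalities, \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{OH} V. Oganesyan and D. Huse, Localization of interacting fermions at high temperature, \emph{Phys. Rev. B} 75 (2007).
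\bibitem{OAI} OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint (2026), github.com/openai/math.
\bibitem{RP} N. Rosenzweig and C. Porter, ``Repulsion of energy levels'' in complex atomic spectra, \emph{Phys. Rev.} 120 (1960).
\bibitem{SW1} P. von Soosten and S. Warzel, The phase transition in the ultrametric ensemble and local stability of Dyson Brownian motion, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{SW2} P. von Soosten and S. Warzel, Non-ergodic delocalization in the Rosenzweig--Porter model, \emph{Lett. Math. Phys.} 109 (2019).
\bibitem{TV} T. Tao and V. Vu, Random matrices: universality of local eigenvalue statistics, \emph{Acta Math.} 206 (2011).
\bibitem{TBT} E. Tarquini, G. Biroli, and M. Tarzia, Level statistics and localization transitions of L\'evy matrices, \emph{Phys. Rev. Lett.} 116 (2016).
\bibitem{Vil} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.
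\bibitem{Weg} F. Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981).
\end{thebibliography}

\end{document}
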